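\documentclass[11pt]{scrarticle}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\newtheorem{MainTheorem}{Theorem}
\newtheorem{Lemma}{Lemma}[section]
\newtheorem{Proposition}[Lemma]{Proposition}
\newtheorem*{Theorem*}{Theorem}
\theoremstyle{definition}
\newtheorem{Definition}[Lemma]{Definition}
\newtheorem*{Example*}{Example}
\theoremstyle{remark}
\newtheorem{Remark}[Lemma]{Remark}
\newcommand{\bF}{\mathbb{F}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\fj}{\mathfrak{j}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\KI}{K_\infty}
\newcommand{\FI}{F_\infty}
\newcommand{\CI}{\mathbb{C}_\infty}
\newcommand{\oK}{\overline{K}}
\newcommand{\uM}{\underline{M}}
\newcommand{\uA}{\underline{A}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\Ex}{\operatorname{Ext}^{1,\mathrm{reg}}}
\newcommand{\HdR}{H_{\mathrm{dR}}}
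\DeclareMathOperator{\Li}{Li}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\pol}{pol}
\DeclareMathOperator{\Fil}{Fil}
\DeclareMathOperator{\Cl}{Cl}
\numberwithin{equation}{section}

\title{Carlitz twists over global function fields: their Bloch groups, Hodge regulators and zeta values}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent\textbf{Abstract:} Gazda and Maurischat described the integral $t$-motivic cohomology of the Carlitz twist $\uA(n)$ over $\bF[\theta]$ by means of polylogarithms. We extend their theorem to every finite separable extension $F$ of $\bF(\theta)$, and complete it to a counterpart of Zagier's conjecture. An explicit differential operator cuts out a Bloch group of rank at most $[F:\bF(\theta)]$, and $\zeta_F(n)$ is an explicit rational multiple of the covolume of its polylogarithms. The Bloch group is defined functorially for all $A$-motives of negative weights. On the tensor category generated by Drinfeld modules, it answers a question of Gazda on Hodge regulators and proves Taelman's conjecture on special $L$-values up to a rational factor. For pure semisimple uniformizable $t$-modules we determine exactly when this conjecture holds. We also show that Gazda's question has no functorial solution for all motives.
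\end{abstract}

{\footnotesize\tableofcontents}

\section{Introduction}
\subsection*{Motivations}
Let $\bF$ be a field with $q$ elements, $K=\bF(\theta)$ and $\KI=\bF(\!(1/\theta)\!)$, with $|\theta|=q$. Let $F/K$ be a separable extension of degree $d$ with ring of integers $\cO_F$, and set $\FI=F\otimes_K\KI$. For $n\geq1$, the zeta value of $F$ and the Carlitz polylogarithm are
\[
\zeta_F(n)=\sum_{0\neq\mathfrak a\subset\cO_F}\frac1{(N\mathfrak a)^n},\qquad
\Li_n(x)=\sum_{i\geq0}\frac{x^{q^i}}{L_i^n},\qquad L_i=(\theta-\theta^q)\cdots(\theta-\theta^{q^i}),
\]
where $N\mathfrak a$ is the monic generator of the norm of $\mathfrak a$. The series $\Li_n(x)$ converges for $|x|<q^{nq/(q-1)}$. By a theorem of Anderson and Thakur \cite{AT}, $\zeta_K(n)$ is a $K$-linear combination of its values.

For a number field, Zagier's conjecture \cite{Zagier} says which combinations of polylogarithms compute zeta values. The formal sums killed by an explicit differential, which is $[x]\mapsto x\wedge(1-x)$ for $n=2$, form the \emph{Bloch group} once functional equations are divided out. Rationally this group should be $K_{2n-1}$, whose rank is at most the degree of the field. The zeta value should be, up to elementary factors, a determinant of polylogarithms of its elements.

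Over function fields, the role of $K_{2n-1}$ is taken by Gazda's module $\Ex_{\cO_F,\infty}(\one,\uA(n))$ of integral regulated extensions with analytic reduction at $\infty$ \cite{G1,G2}. Here $\uA(n)=(F[t],(t-\theta)^{-n})$ is the $n$th Carlitz twist. Dropping integrality gives a larger module $\Ex_{F,\infty}(\one,\uA(n))$. Let $D_n(F)$ be the set of $\alpha\in F$ at which $\Li_n$ converges at all infinite places. Each $\alpha\in D_n(F)$ has a \emph{polylog class} $[\alpha]$ in the larger module, represented by $\alpha/(t-\theta)^n$. With $\tilde\pi$ the Carlitz period, the first main theorem of \cite{GM} reads as follows.

\begin{Theorem*}[Gazda--Maurischat]
The classes $[\alpha]$ with $\alpha\in\bF[\theta]$ and $\deg\alpha<n$ generate $\Ex_{\bF[\theta],\infty}(\one,\uA(n))$ over $\bF[t]$. A combination $\sum a_i(t)[\alpha_i]$ vanishes precisely when $\sum a_i(\theta)\Li_n(\alpha_i)\in\bF[\theta]\tilde\pi^n$.
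\end{Theorem*}

Its authors point out the resemblance with Zagier's conjecture. Besides the restriction to $F=K$, one thing is missing: this cohomology is too large to be a Bloch group. Its rank over $\cO_F$ is $nd-d_n$, where $d_n$ counts the infinite places $v$ with $\tilde\pi^n\in F_v$ \cite{G2}, whereas $\Li_n$ takes values in the $d$-dimensional space $\FI$.

The same difficulty occurs for any $A$-motive $\uM$ of negative weights, over any coefficient ring $A$. Its \emph{unit module} $U(\uM)$ is an extension of $\Ex_{\cO_F,\infty}(\one,\uM)$ by a module $\Lambda^+$ of periods. The regulator of \cite{G2} records the whole polar part of a unit along the diagonal. The \emph{Hodge regulator} retains only its image under a map
\[
\lambda:U(\uM)\longrightarrow W\otimes_K\KI,\qquad W=\HdR(\uM)/\Fil^0
\]
(see Section \ref{sec:tools}). For $\uA(n)$ one has $W=F$, and $\lambda$ is given by $\Li_n$. Two statements have been proposed about $\lambda$.
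\begin{enumerate}
\item[(G)] There is a natural submodule of $\Ex_{\cO_F,\infty}(\one,\uM)$ whose image in the quotient $(W\otimes_K\KI)/\KI\lambda(\Lambda^+)$ is a lattice of full rank.
\item[(T)] There are $\dim_KW$ units whose images under $\lambda$ have determinant in $K^\times L(\uM)$ with respect to a $K$-basis of $W$. Here $L(\uM)$ is the special $L$-value.
\end{enumerate}
Statement (G) is put forward in the introduction of \cite{G2}. When $\uM$ is dual to the motive of a $t$-module, $U(\uM)$ is Taelman's unit module (see \cite{G3}), and (T) is Taelman's conjecture \cite{T1} up to a rational factor.

Statement (T) holds for Drinfeld modules by the class formula \cite{T2,ANT2}. Angl\`es, Ngo Dac and Tavares Ribeiro \cite{ANT1} proved it for a class of $t$-modules containing the mixed, $A$-finite, uniformizable ones with $\Fil^0=0$, and observed that it does not hold for all $t$-modules. Related formulas are found in \cite{APT,GG}.

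\subsection*{Results}
We first extend the theorem above to all $F$. On $\FI$ we use the maximum of the absolute values at the infinite places.

\begin{MainTheorem}\label{thm:polylog}
\begin{enumerate}
\item The classes $[\alpha]$, $\alpha\in D_n(F)$, generate $\Ex_{F,\infty}(\one,\uA(n))$. If every element of $\FI$ is at distance $<\rho$ from $\cO_F$, for some $\rho\leq q^{n/(q-1)}$, then the classes with $\alpha\in\cO_F$ and $|\alpha|<q^n\rho$ generate $\Ex_{\cO_F,\infty}(\one,\uA(n))$.
\item Fix an infinite place of $F$. Then $\sum a_i(t)[\alpha_i]=0$ if, and only if, the value of $\sum a_i(\theta)\Li_n(\alpha_i)$ at this place lies in $\bF[\theta]\tilde\pi^n$.
\end{enumerate}
\end{MainTheorem}

A suitable $\rho$ exists for all large $n$. The theorem of Gazda and Maurischat is the case $F=K$, $\rho=1$. The second part is also closely related to Yu's theorem \cite{Yu}.

We now define the differential. Let $k\geq1$ be minimal with $q^k\geq n$, and let $\partial^{(j)}$ be the hyperderivatives of $F$ with respect to $\theta$, extended $\bF[t]$-linearly. Set
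\begin{equation}\label{eq:deltan}
\delta_n(\alpha)=\Bigg(\partial^{(j)}\bigg(\sum_{i=0}^{k-1}\alpha^{q^i}\prod_{l=i+1}^{k-1}(t-\theta^{q^l})^n\bigg)\bigg|_{t=\theta}\Bigg)_{1\leq j<n}\in F^{n-1}.
\end{equation}
For $n\leq q$ this is $(\partial^{(1)}\alpha,\dots,\partial^{(n-1)}\alpha)$. For any $n$, let $\cJ_n\subset F^{n-1}$ be the $\cO_F$-module generated by the latter vectors for $\alpha\in\cO_F$. We write $\mathfrak d_F$ for the discriminant of $\cO_F$, $\Cl_F(n)$ for the class module of $\uA(n)$ over $\cO_F$, and $|X|$ for a generator of the Fitting ideal of a finite module $X$, written in the variable $\theta$.

\begin{MainTheorem}\label{thm:zagier}
The rule $\sum a_i(t)[\alpha_i]\mapsto\sum a_i(\theta)\delta_n(\alpha_i)$ defines a map
\[
\delta_n:\Ex_{\cO_F,\infty}(\one,\uA(n))\longrightarrow\cJ_n
\]
with finite cokernel. Its kernel, the \emph{Bloch group} $\cB_n(F)$, has rank $d-d_n$. The sums $\sum a_i(\theta)\Li_n(\alpha_i)$ for which $\sum a_i(t)[\alpha_i]\in\cB_n(F)$ form an $\bF[\theta]$-lattice of rank $d$ in $\FI$. If $R_n(F)$ is its covolume with respect to $\cO_F$, then, up to $\bF^\times$,
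\[
\zeta_F(n)=\frac{|\Cl_F(n)|\cdot|\operatorname{coker}\delta_n|}{\mathfrak d_F^{\,n(n-1)/2}\,L_{k-1}^{\,n(n-1)d}}\cdot R_n(F).
\]
\end{MainTheorem}

For $n=2$, Bloch's condition $\sum a_i\,x_i\wedge(1-x_i)=0$ thus becomes $\sum a_i(\theta)\,d\alpha_i=0$.

\begin{Example*}
Let $q$ be odd, $F=\bF(\eta)$ with $\eta^2=\theta$, and $n=2$. Theorem \ref{thm:polylog} with $\rho=1$ gives the generators $[1],[\eta],[\eta^2],[\eta^3]$. The Bloch group is generated by $[1]$ and $3t[\eta]-[\eta^3]$, and
\[
\zeta_F(2)=\Li_2(1)\cdot\frac{3\theta\Li_2(\eta)-\Li_2(\eta^3)}{2\eta^3}.
\]
\end{Example*}

The existence of some lattice of covolume in $K^\times\zeta_F(n)$ is within the scope of \cite{ANT1}. Theorem \ref{thm:zagier} gives equations for a canonical one, together with the rational factor.

These equations make sense for all motives. In Section \ref{sec:bloch} we construct a canonical subspace $\Fil^0_\nabla\subset\Fil^0$. We call $\Fil^0$ \emph{horizontal} when the two are equal.

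\begin{MainTheorem}\label{thm:general}
Let $A$ be any coefficient ring, $F$ a finite separable extension of its fraction field $K$, and $\uM$ an $A$-motive over $F$ of negative weights. There is a submodule $\cB(\uM)\subset\Ex_{\cO_F,\infty}(\one,\uM)$, functorial in $\uM$, with the following properties.
\begin{enumerate}
\item Its preimage $Z(\uM)$ in $U(\uM)$ is canonically a lattice of full rank in the space $(\HdR/\Fil^0_\nabla)\otimes_K\KI$, with covolume in $K^\times L(\uM)$.
\item If $\Fil^0$ is horizontal, then {\rm(T)} holds, and so does {\rm(G)}: the Hodge regulator induces an isomorphism
\[
\cB(\uM)\otimes_A\KI\xrightarrow{\ \sim\ }(W\otimes_K\KI)/\KI\lambda(\Lambda^+).
\]
\item $\Fil^0$ is horizontal if it is zero. It is also horizontal if $\uM$ is obtained from motives of Drinfeld modules, Artin motives and motives of rank one by direct sums, tensor products, duals and subquotients.
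\end{enumerate}
\end{MainTheorem}

This covers, for instance, tensor products and symmetric powers of Drinfeld modules of rank $\geq2$, for which $\Fil^0\neq0$. Our last result shows that horizontality cannot be dispensed with.

\begin{MainTheorem}\label{thm:sharp}
Let $A=\bF[t]$.
\begin{enumerate}
\item Let $\uM$ be the dual of an effective $t$-motive over $K$. Assume that $\uM$ is rigid analytically trivial, pure of negative weight, and semisimple over $\oK$ up to isogeny. Then {\rm(T)} holds if, and only if, $\Fil^0$ is horizontal. In particular, {\rm(T)} fails for the simple, pure, uniformizable $t$-module
$t\mapsto\left(\begin{smallmatrix}\theta&1+\tau\\ \tau&\theta\end{smallmatrix}\right)$.
\item Let $q>2$ and $F=\bF_{q^2}(\theta)$. No functorial choice of submodules satisfies {\rm(G)} for all rigid analytically trivial $t$-motives over $F$ of negative weights.
\end{enumerate}
\end{MainTheorem}

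We do not obtain a necessary and sufficient condition for (T) without the assumptions of the first part.

\section{Tools and notations from the general theory}\label{sec:tools}
\subsection{Notation}
Until the end of Section \ref{sec:bloch}, $A$ is the ring of functions regular outside a closed point $\infty$ on a smooth, projective, geometrically irreducible curve over $\bF$. The symbols $K,\KI,F,\FI$ keep their meaning, $\cO=\cO_F$, and $\CI$ is a completed algebraic closure of $\KI$. We fix $t\in A$ such that $K/\bF(t)$ is finite separable.

The ring $A\otimes\cO=A\otimes_\bF\cO$ is regular of dimension two. In it we write $t=t\otimes1$ and $\theta=1\otimes t$, and we let $\fj$ be the kernel of the multiplication map to $\cO$. Structures of modules over $A$, $K$ or $\KI$ always refer to the left factor. The twist $x\mapsto x^{(1)}$ is the $q$th power map on the right factor. We denote by $\|\cdot\|_\rho$ the Gauss norm of radius $\rho\geq1$ in the variable $t$, and set $\|\cdot\|=\|\cdot\|_1$. Thus $\|x^{(1)}\|_{\rho^q}=\|x\|_\rho^q$.

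\subsection{Anderson $A$-motives and their extensions}
An $A$-motive $\uM$ over $F$ is a finite projective $A\otimes F$-module $M_F$ with a twist-semilinear map $\tau:M_F\to M_F[\fj^{-1}]$ whose linearization is an isomorphism outside $\fj$. Let $M\subset M_F$ be its maximal model \cite{G1}. We only use that $M$ is functorial, finite projective over $A\otimes\cO$, spans $M_F$, and satisfies $\tau M\subset M[\fj^{-1}]$. Writing $\langle\tau M_F\rangle$ for the span of $\tau M_F$, put
\[
M'_F=M_F+\langle\tau M_F\rangle,\qquad M'=M'_F\cap M[\fj^{-1}],\qquad\Lie=M'/M .
\]
A subscript $R$ denotes base change to an $\cO$-algebra $R$.

Fix $n$ with $M'\subset\fj^{-n}M$. The quotient $\fj^{-n}M/M'$ has no associated prime other than $\fj$, so $M'$ is reflexive, hence projective. The module $\Lie$ has no $\cO$-torsion and is finite projective over $A$. As $t-\theta$ is nilpotent on it, the action of $A$ on $\Lie_\infty:=\Lie_{\FI}$ extends continuously to $\KI$. The $\fj$-adic filtration shows that $\Lie_F=\Lie\otimes_AK$ and $\Lie_\infty=\Lie\otimes_A\KI$.

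Let $\cM=M\otimes_{\cO[t]}\FI\langle t\rangle$, where $\FI\langle t\rangle$ is the Tate algebra; it contains $M'$. We take the following descriptions from \cite{G1,G2} as definitions, so that rigid analytic triviality is not required. One has
\[
\Ex_F(\one,\uM)=M'_F/(1-\tau)M_F,\qquad\Ex_{\cO}(\one,\uM)=M'/(1-\tau)M .
\]
The additional subscript $\infty$ selects the classes of elements of $(1-\tau)\cM$. The class module is $\cM/(M'+(1-\tau)\cM)$. Finally,
\[
U=U(\uM)=\{\xi\in\cM\mid(1-\tau)\xi\in M'\}/M,\qquad\Lambda^+=\{\xi\in\cM\mid\tau\xi=\xi\}.
\]

Write $M$ as a direct summand of $\cO[t]^r$. Then $\tau x=\Theta x^{(1)}$ for a matrix $\Theta$ with entries in $(t-\theta)^{-n}\cO[t]$, chosen to vanish on the twisted complement. We always assume that the \emph{weights are negative}. This means that for some $m\geq1$ the entries of $\Theta_m=\Theta\Theta^{(1)}\cdots\Theta^{(m-1)}$ have negative degree in $t$. Then $\sum_k\tau^k$ inverts $1-\tau$ on $R(\!(1/t)\!)^r$. Hence, for flat $\cO$-algebras $R_0\subset R$,
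\begin{equation}\label{eq:descent}
f\in M_R\ \text{ and }\ (1-\tau)f\in M'_{R_0}\quad\Longrightarrow\quad f\in M_{R_0}.
\end{equation}
In particular $\Ex_\cO$ injects into $\Ex_F$. Moreover $\Lambda^+$ injects into $U$, with quotient $\Ex_{\cO,\infty}(\one,\uM)$.

\subsection{The $\xi$ functions}
Let $R$ be $\FI$, or $\CI$ with a $K$-embedding of $F$, and set
\[
\Xi_R=\{\xi\in M\otimes_{\cO[t]}R\langle t\rangle\mid(1-\tau)\xi\in M'_R\}.
\]
Fix $c\geq\max(1,\|\Theta\|)$ and $0<\epsilon<\min(c^{-1},|\theta|^{-n})$. We call $x$ \emph{small} if $\|x\|\leq\epsilon$. The map $\tau$ contracts small elements, so $1-\tau$ permutes them, with inverse $e\mapsto\xi_e=\sum_k\tau^ke$. No nonzero element of $M'$ is small.

For $e\in M'_R$ and $k\geq1$, the element $\tau^ke$ lies in $\tau M_R$ up to a denominator which does not vanish at $t=\theta$. Its Laurent expansion at $\theta$ therefore has a class $\ell_k(e)\in\Lie_R$. We let $\ell_0(e)$ be the class of $e$. The $\ell_k$ are $A$-linear and send $M'_F$ to $\Lie_F$.

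\begin{Lemma}\label{lem:xi}
Every $\xi\in\Xi_R$ extends meromorphically to the $t$-line, with poles among the $\theta^{q^i}$, $i\geq0$. Its expansion at $\theta$ defines a \emph{polar part} $\pol(\xi)\in\Lie_R$.
\begin{enumerate}
\item For small $e\in M'_R$, one has $\pol(\xi_e)=\sum_k\ell_k(e)$. For $e$ of bounded degree in $t$, this is $\ell_0(e)+O(\|e\|^q)$.
\item The following are equivalent: $\xi\in M_R$; $\xi$ is rational in $t$; $\pol(\xi)=0$.
\end{enumerate}
\end{Lemma}
\begin{proof}
We may assume that $R$ is a field. If the numerators of $\Theta$ and $e$ have degrees at most $a$ and $b$, then
\[
\|\tau^ke\|_\rho\leq\rho^{ak+b}(c\|e\|)^{q^k}\qquad(\rho\geq1).
\]
So for small $e$ the series $\xi_e$ converges on each disc, once multiplied by the finitely many $(t-\theta^{q^i})^n$ which vanish there. By density of $M_R$, any $\xi\in\Xi_R$ is $f+\xi_e$ with $f\in M_R$ and $e\in M'_R$ small. This proves everything but (2).

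Write $\xi=e+\tau\xi$. At $\theta^{q^{i+1}}$, $e$ is regular and the linearization of $\tau$ is invertible. Hence $\xi$ has a pole there if and only if it has one at $\theta^{q^i}$. A rational $\xi$ thus has $\pol(\xi)=0$, and if $\pol(\xi)=0$ then $\xi$ is entire.

Suppose $\xi$ is entire. We have $\xi=e_m+\Theta_m\xi^{(m)}$ with $e_m$ rational. Choose $\rho_0>1$ and $b$ such that $\|\xi\|_{\rho_0}\leq\rho_0^b$, and such that $\|\Theta_m\|_\rho\leq1$ and $\|e_m\|_\rho\leq\rho^b$ for $\rho\geq\rho_0$. By induction on $i$, $\|\xi\|_\rho\leq\rho^b$ for $\rho=\rho_0^{q^{mi}}$. So $\xi$ is a polynomial.
\end{proof}

We put $W=\Lie_F/\fj\Lie_F$, and let $\lambda(\xi)$ be the reduction of $\pol(\xi)$ modulo $\fj$.

\subsection{The unit module}
Let $z$ be a variable. For $e\in M'_F$ put $\log_z(e)=\sum_k\ell_k(e)z^k$, and extend $\log_z$ to $M'_F[\![z]\!]$ by linearity. It vanishes on $(1-z\tau)M_F[\![z]\!]$.

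The first part of the next proposition is \cite[Thm.~B]{G2} for rigid analytically trivial motives. We include a proof because the second part relies on it.

\begin{Proposition}\label{prop:units}
\begin{enumerate}
\item The map $\pol$ embeds $U$ as a lattice of full rank in $\Lie_\infty$.
\item Each unit has a multiple $\xi$, by a nonzero element of $A$, with the following property. There is $e(z)\in M'[z]$ such that the coefficients of $\log_ze(z)$ tend to $0$ and have sum $\pol(\xi)$.
\end{enumerate}
\end{Proposition}
\begin{proof}
Injectivity follows from Lemma \ref{lem:xi} and \eqref{eq:descent}.

We show that $\pol(U)$ is discrete. Let $S$ be an $F$-linear complement of $M_F$ in $M'_F$. By Lemma \ref{lem:xi}, the additive map $e\mapsto\pol(\xi_e)$ is a homeomorphism between neighborhoods of $0$ in $S\otimes_F\FI$ and $\Lie_\infty$. Suppose that $\pol(\xi_e)=\pol(\xi)$ for a unit $\xi$, so that $\xi-\xi_e\in M_{\FI}$. Consider
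\[
f=(1-\tau)^{-1}e\in\FI(\!(1/t)\!)^r .
\]
It differs from an element of $\cO(\!(1/t)\!)^r$ by a polynomial, so its coefficients of negative degree lie in $\cO$. All coefficients of $f$ are given by additive polynomials over $F$ in the coordinates of $e$. The ideal generated by those of negative degree is generated by finitely many of them. As $\cO$ is discrete in $\FI$, they all vanish at $e$ if $e$ is close enough to $0$. Then $f$ is a polynomial of bounded degree, and it is small if $e$ is close enough to $0$. Hence $\xi_e=f$ and $\pol(\xi)=0$.

Let $\cM_0\subset\cM$ be the $\bF[t]$-module of small elements, and put
\[
P_0=\cM/(M+\cM_0),\qquad P_1=\cM/(M'+\cM_0).
\]
These are finitely generated over $\bF[t]$, since $\FI/\cO$ is compact. Recall that $M'\cap\cM_0=0$ and that $1-\tau$ is bijective on $\cM_0$. So the projection $P_0\to P_1$ has kernel $\Lie$, and $1-\tau:P_0\to P_1$ has kernel $U$. The rank of $U$ is therefore at least that of $\Lie$. Discreteness gives equality, and (1) follows.

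Equality also shows that $1-z\tau:P_0\otimes\bF(t)[z]\to P_1\otimes\bF(t)[z]$ is surjective at $z=1$. It is thus split surjective near $z=1$, and its kernel specializes onto $U\otimes\bF(t)$. After clearing denominators, a multiple $\xi$ of a given unit equals $x(1)$ for some $x(z)\in P_0[z]$ killed by $1-z\tau$. Lift $x(z)$ to $f(z)\in M_F[z]$, and write
\[
(1-z\tau)f(z)=e(z)-y(z),\qquad e(z)\in M'[z],\quad y(z)\in(\cM_0\cap M'_F)[z].
\]
Then $\log_ze(z)=\log_zy(z)$, and $\xi$ is represented by $f(1)+\xi_{y(1)}$. Lemma \ref{lem:xi} gives (2).
\end{proof}

\begin{Remark}
The proposition applies to $\uA(n)$ even when the characteristic divides $n$. The drop of rank found in \cite[\S6]{GM} concerns a matrix computed with $\KI$ acting through $\theta$. The regulator is linear for the action through $t$.
\end{Remark}

\section{The covolume of the unit module}
We need the class formula up to a rational factor, for motives which need not come from Anderson modules. We follow the method of \cite{ANT2,CGL}, which compares $M$ with its multiples.

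For $0\neq a\in\cO$, the inclusion of $M/aM$ in $M'/aM'$ becomes an isomorphism over $K$. So we may define $P_a(z)=\det_K(1-z\tau\mid K\otimes_AM/aM)$, and likewise $P_v(z)$ for a maximal ideal $v$ of $\cO$. As $\tau$ is nilpotent on $vM/v^iM$, we have $P_a=\prod_{v\mid a}P_v$.

Over $\oK$, $\tau$ permutes the eigenspaces of $\cO/v$ cyclically, so $P_v$ is a polynomial in $z^{\deg v}$. Since $\tau^m$ lowers degrees in $t$, the eigenvalues of $\tau$ have absolute value at most $|\theta|^{-1/m}$. Consequently
\[
L(\uM,z)=\prod_vP_v(z)^{-1}
\]
converges both in $K[\![z]\!]$ and in $\KI\langle z\rangle^\times$. We set $L(\uM)=L(\uM,1)$. For a Carlitz twist, $L(\uA(n))=\zeta_F(n)$.

Choose an $A$-linear section $s$ of $M'\to\Lie$. Reducing modulo $z$ shows that
\begin{equation}\label{eq:split}
M'[\![z]\!]=s(\Lie)[\![z]\!]\oplus(1-z\tau)M[\![z]\!].
\end{equation}
Let $D(z)\in1+zK[\![z]\!]$ be the determinant of $\log_z\circ\,s$ on $\Lie_F[\![z]\!]$.

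\begin{Lemma}\label{lem:formal}
The quotient $D(z)/L(\uM,z)$ lies in $A[\![z]\!]$.
\end{Lemma}
\begin{proof}
Repeat the construction for the pair $aM\subset aM'$, whose quotient is $a\Lie$. This gives a section $s_a$ and a determinant $D_a(z)$. Let $u:a\Lie[\![z]\!]\to\Lie[\![z]\!]$ be $s_a$ followed by the first projection in \eqref{eq:split}. Then $D_a=D\cdot\det u$, and $u$ is the inclusion modulo $z$.

The maps $u$ and $1-z\tau:(M/aM)[\![z]\!]\to(M'/aM')[\![z]\!]$ have the same cokernel, namely
\[
M'[\![z]\!]\big/\big(aM'[\![z]\!]+(1-z\tau)M[\![z]\!]\big).
\]
Each is a map between projective $A[\![z]\!]$-modules of equal rank. The Fitting ideal of the cokernel is therefore both $\det(u)\,\mathfrak aA[\![z]\!]$ and $P_a\,\mathfrak bA[\![z]\!]$, for nonzero ideals $\mathfrak a,\mathfrak b$ of $A$. Setting $z=0$ gives $\mathfrak a=\mathfrak b$. Hence $D\cdot P_a\in D_a\cdot A[\![z]\!]^\times$.

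Fix $N\geq1$. We have $\ell_k(ae)=a^{q^k}\ell_k(e)$, and $\ell_k(M')$ lies in a finitely generated $A\otimes\cO$-submodule of $\Lie_F$. So for sufficiently divisible $a$ we have $\ell_k(aM')\subset a\Lie$ for all $k<N$, and $D_a$ has coefficients in $A$ modulo $z^N$. If $a$ also lies in all primes of degree $<N$, then $P_a\equiv L(\uM,z)^{-1}$ modulo $z^N$. As $N$ is arbitrary, the lemma follows.
\end{proof}

\begin{Proposition}\label{prop:covol}
The covolume of $\pol(U)$ in a $K$-basis of $\Lie_F$ lies in $K^\times L(\uM)$.
\end{Proposition}
\begin{proof}
Take a basis of $\Lie_F$ whose $A$-span contains $\Lie$. Take units $\xi_i$ forming a basis of $U\otimes_AK$, with $e_i(z)$ as in Proposition \ref{prop:units}. By \eqref{eq:split}, $\det(\log_ze_i(z))\in D(z)A[\![z]\!]$. By Lemma \ref{lem:formal},
\[
\det(\log_ze_i(z))/L(\uM,z)\in A[\![z]\!]\cap\KI\langle z\rangle=A[z].
\]
Evaluate at $z=1$, where the determinant is $\det(\pol\xi_i)\neq0$.
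\end{proof}

\section{Bloch groups of $A$-motives}\label{sec:bloch}
\subsection{Horizontal vectors}
The completion $F[\![\fj]\!]$ of $A\otimes F$ at $\fj$ has uniformizer $t-\theta$ and residue field $F$. It contains the left copy of $K$. As $F/K$ is separable, Hensel's lemma gives a unique subfield $\tilde F$ which contains this copy and maps isomorphically onto $F$. Each element of the right copy of $F$ is congruent modulo $\fj$ to an element of $\tilde F$. Taking $q^k$th powers,
\begin{equation}\label{eq:frob}
x^{(k)}\in\tilde F+\fj^{q^k}F[\![\fj]\!]\qquad(x\in A\otimes F).
\end{equation}

Let $\fq$ and $\fp$ be the $F[\![\fj]\!]$-lattices spanned by $M_F$ and $\tau M_F$ respectively. Following Pink \cite{Pink}, $\HdR=\fp/\fj\fp$, and $\Fil^0$ is the image of $\fp\cap\fq$. Thus $\Lie_F=\fp/(\fp\cap\fq)$ and $W=\HdR/\Fil^0$.

\begin{Proposition}\label{prop:H}
There is a unique $\tilde F$-subspace $H\subset\fp$ which maps isomorphically onto $\HdR$ and satisfies
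\[
\tau^k\big(M_F[\fj^{-1}]\big)\subset H+\fj^{q^k}\fp\qquad\text{for all }k\geq1.
\]
It is compatible with morphisms, tensor products, duals and separable extensions of $F$.
\end{Proposition}
\begin{proof}
For $k\geq1$, consider the prime $\fj_k=\{x\in A\otimes F\mid x^{(k)}\in\fj\}$. It does not contain $t-\theta$. So $M_F$, $\langle\tau M_F\rangle$ and $M_F[\fj^{-1}]$ have the same localization at $\fj_k$. Applying $\tau^k$, we see that $\tau^kM_F$ and $\tau^{k+1}M_F$ span the same $F[\![\fj]\!]$-lattice. By induction this lattice is $\fp$.

Choose $b_i\in M_F$ forming a basis of this localization. The $\tau^kb_i$ form a basis of $\fp$; let $H_k$ be their $\tilde F$-span. The coordinates of an element of $M_F[\fj^{-1}]$ are fractions $x/y$ with $y^{(k)}\notin\fj$. So \eqref{eq:frob} gives $\tau^k(M_F[\fj^{-1}])\subset H_k+\fj^{q^k}\fp$. In particular $H_{k+1}\subset H_k+\fj^{q^k}\fp$. The sections $\HdR\to H_k\subset\fp$ therefore converge $\fj$-adically, and we take for $H$ the image of the limit.

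For any $H$ as in the statement, counting dimensions shows that $H+\fj^{q^k}\fp$ is the $\tilde F$-span of $\tau^kM_F$ and $\fj^{q^k}\fp$. This gives uniqueness and functoriality. Uniqueness gives the compatibility with tensor products and extensions of $F$. The case of duals follows from the evaluation morphism.
\end{proof}

\begin{Definition}
We set $\Fil^0_\nabla=H\cap\fq$, viewed as a subspace of $\Fil^0$. We let $W^\nabla\cong\HdR/\Fil^0_\nabla$ be the image of $H$ in $\Lie_F$.
\end{Definition}

A subspace with a similar role is used in \cite{ANT1}. The map $W^\nabla\to W$ is surjective, and it is bijective exactly when $\Fil^0$ is horizontal.

By Proposition \ref{prop:H}, $\ell_k(M'_F)\subset W^\nabla$ as soon as $k\geq1$ and $q^k\geq n$. Hence the sum
\[
\delta(e)=\sum_{k\geq0}\ell_k(e)\in\Lie_F/W^\nabla\qquad(e\in M'_F)
\]
is finite. It vanishes on $(1-\tau)M_F$ by telescoping. So $\delta$ is an $A$-linear map on $\Ex_F(\one,\uM)$, functorial in $\uM$.

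\begin{Definition}
The \emph{Bloch group} $\cB(\uM)$ is the kernel of $\delta$ on $\Ex_{\cO,\infty}(\one,\uM)$.
\end{Definition}

\subsection{Proof of Theorem \ref{thm:general}}
Let $\xi$ be a unit, and write $\delta(\xi)$ for $\delta((1-\tau)\xi)$. As $M_F$ is dense in $\cM$, we have $\xi=f+\xi_e$ with $f\in M_F$ and $e\in M'_F$ small. Then $\delta(\xi)=\delta(e)$, and Lemma \ref{lem:xi} gives
\begin{equation}\label{eq:key}
\pol(\xi)\equiv\delta(\xi)\pmod{W^\nabla\otimes_K\KI}.
\end{equation}
By Proposition \ref{prop:units}, the map $\delta:U\otimes_AK\to\Lie_F/W^\nabla$ is therefore surjective. Moreover $\pol$ identifies the extensions to $\KI$ of the two exact sequences
\[
\begin{gathered}
0\to Z(\uM)\otimes_AK\to U\otimes_AK\to\Lie_F/W^\nabla\to0,\\
0\to W^\nabla\to\Lie_F\to\Lie_F/W^\nabla\to0,
\end{gathered}
\]
and it is the identity on the last terms. So $\pol(Z(\uM))$ is a lattice of full rank in $W^\nabla\otimes_K\KI$, with the same covolume as $\pol(U)$ modulo $K^\times$. Proposition \ref{prop:covol} gives (1). Part (2) follows, since in that case $W^\nabla\cong W$, and $\cB(\uM)=Z(\uM)/\Lambda^+$.

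The first assertion of (3) is clear. For the second, write the elements of $\fp[\fj^{-1}]$ as Laurent series $\sum h_i(t-\theta)^i$ with $h_i\in H$. Call $\uM$ \emph{graded} if $\fq$ contains each term of each of its elements. Taking constant terms of elements of $\fp\cap\fq$ shows that $\Fil^0$ is then horizontal.

If $\fj^{a+1}\fp\subset\fq\subset\fj^a\fp$ for some $a$, then $\uM$ is graded. This covers motives of Drinfeld modules, Artin motives and motives of rank one. A saturated submotive spans $H_1(\!(t-\theta)\!)$ for a subspace $H_1\subset H$, by functoriality. Its lattice is the intersection of $\fq$ with this space, and the lattice of the quotient is the image of $\fq$. So subquotients of graded motives are graded.

Finally, $\uM$ is graded if and only if $\fq$ has a basis of the form $(t-\theta)^{w_i}h_i$ with $(h_i)$ a basis of $H$: take a basis adapted to the filtration by the $H\cap\fj^a\fq$. This property is stable under direct sums, tensor products and duals.\qed

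\section{Carlitz twists}\label{sec:carlitz}
From now on $A=\bF[t]$. In this section $\uM=\uA(n)$, so that
\[
M=\cO[t],\qquad M'=(t-\theta)^{-n}\cO[t],\qquad\tau x=x^{(1)}/(t-\theta)^n .
\]
Here $W=F$, and $\lambda(\xi)$ is the value of $(t-\theta)^n\xi$ at $t=\theta$.

We use the following facts from \cite[\S2 and \S4.1]{GM}. The $\tau$-invariants of $\CI\langle t\rangle$ are $\bF[t]\omega^n$, where $\omega$ is the Anderson--Thakur function, and $\lambda(\omega^n)=\pm\tilde\pi^n$. Both $\omega^n$ and $\tilde\pi^n$ are defined over $F_v$ exactly when $(-\theta)^{n/(q-1)}\in F_v$, so $\Lambda^+$ has rank $d_n$. For $|\alpha|<q^{nq/(q-1)}$, the series $\xi^\alpha=\sum_i\tau^i(\alpha/(t-\theta)^n)$ converges, and $\lambda(\xi^\alpha)=\Li_n(\alpha)$.

\subsection{Polylog classes}
\begin{proof}[Proof of Theorem \ref{thm:polylog}]
Let $\xi\in\FI\langle t\rangle$ be such that $g=(t-\theta)^n\xi-\xi^{(1)}$ lies in $F[t]$. Subtracting an element of $F[t]$ from $\xi$ does not change the class of $(1-\tau)\xi$. So we may assume $\|\xi\|<\rho$, for any given $\rho\leq q^{n/(q-1)}$. Then $g=\sum\alpha_it^i$ with $|\alpha_i|<q^n\rho$, and the class is $\sum t^i[\alpha_i]$. As $\tau^i\xi\to0$, we also have
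\begin{equation}\label{eq:xisum}
\xi=\sum t^i\xi^{\alpha_i}.
\end{equation}
If $g\in\cO[t]$ and $\rho$ is as in the theorem, we can subtract an element of $\cO[t]$ instead, and then $\alpha_i\in\cO$. This proves (1).

For (2), embed $F$ in $\CI$ at the given place. Put $g=\sum a_i\alpha_i$ and $\xi=\sum a_i\xi^{\alpha_i}$. If the class vanishes, then $\xi\in F[t]+\bF[t]\omega^n$, so $\lambda(\xi)\in\bF[\theta]\tilde\pi^n$.

Conversely, suppose $\lambda(\xi)\in\bF[\theta]\tilde\pi^n$. After subtracting an element of $\bF[t]\omega^n$ we have $\lambda(\xi)=0$, that is, $g(\theta)+\xi^{(1)}(\theta)=0$. We apply the criterion of \cite[Thm.~3.1.1, Prop.~3.1.3]{ABP}. It concerns a vector $\psi$ over $\CI\langle t\rangle$ with $\psi^{(-1)}=\Phi\psi$, where $\Phi$ has entries in $\oK[t]$ and $\det\Phi$ vanishes only at $\theta$. It states that each $\oK$-linear relation among the entries of $\psi(\theta)$ is the value at $\theta$ of a $\oK[t]$-linear relation among those of $\psi$. Take
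\[
\Phi=\begin{pmatrix}(t-\theta)^n&0\\g&1\end{pmatrix},\qquad\psi=(\omega^{(1)})^{-n}\begin{pmatrix}1\\\xi^{(1)}\end{pmatrix}.
\]
We find that $\xi$ is rational. By Lemma \ref{lem:xi} and \eqref{eq:descent}, $\xi\in F[t]$, so the class vanishes.
\end{proof}

\subsection{Relation with zeta values}
\begin{proof}[Proof of Theorem \ref{thm:zagier}]
\emph{The differential.} Consider the ring isomorphism
\[
T:F[t]/(t-\theta)^n\longrightarrow F[X]/(X^n)=F\oplus F^{n-1},\qquad t\mapsto\theta,\quad\alpha\mapsto\sum_j\partial^{(j)}(\alpha)X^j .
\]
It carries $\tilde F$ onto the constants $F$, by the uniqueness of $\tilde F$. Let $T'$ be its component in $F^{n-1}$.

Identify $\Lie_F$ with $F[t]/(t-\theta)^n$ through multiplication by $(t-\theta)^n$, and put $b=\prod_{l=1}^{k-1}(t-\theta^{q^l})^n$. By Proposition \ref{prop:H}, $W^\nabla$ is spanned over $\tilde F$ by the class of $\tau^k(1)$, which is $b^{-1}$. So $x\mapsto T'(bx)$ identifies $\Lie_F/W^\nabla$ with $F^{n-1}$. Since
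\[
\ell_i\big(\alpha/(t-\theta)^n\big)=\alpha^{q^i}\prod_{l=1}^i(t-\theta^{q^l})^{-n},
\]
this identification turns $\delta$ into the map $\delta_n$ of \eqref{eq:deltan}. As $T'(\cO[t])\subset\cJ_n$, integral classes map into $\cJ_n$. The cokernel is finite because $\delta$ is surjective over $K$.

\emph{The lattice.} We now have $\cB_n(F)=\cB(\uA(n))$, and $\Fil^0=0$. By Theorem \ref{thm:general}, $\lambda$ embeds $Z=Z(\uA(n))$ as a lattice of rank $d$ in $\FI$, and $\cB_n(F)$ has rank $d-d_n$. By \eqref{eq:xisum}, the elements of $Z$ are, modulo $F[t]$, exactly the sums $\sum a_i\xi^{\alpha_i}$ with $\sum a_i[\alpha_i]\in\cB_n(F)$. So $\lambda(Z)$ is the set described in the theorem.

\emph{The rational factor.} Let $E=C^{\otimes n}$ be the $n$th tensor power of the Carlitz module. Fang's class formula \cite[Thm.~1.10]{Fang} states that $\zeta_F(n)$ is the covolume of $\exp_E^{-1}(E(\cO))$ with respect to $\Lie_E(\cO)$, multiplied by $|E(\FI)/(E(\cO)+\exp_E\Lie_E(\FI))|$.

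Division by $(t-\theta)^n$ identifies $M'_R/(1-\tau)M_R$ with $(t-\theta)^{-n}R[t]_{\deg<n}=E(R)$. On the latter, $\sum_i\ell_i$ is $t$-equivariant and tangent to the identity, so it is $\log_E$. Hence $(1-\tau)\xi$ has class $\exp_E(\pol\xi)$ when $\xi=\xi^\alpha$ with $\alpha\in\FI$ close to $0$, and when $\xi\in\FI[t]$. These elements generate $\Xi_{\FI}$ over $\bF[t]$, so the same holds for all $\xi\in\Xi_{\FI}$. Also $\pol(\Xi_{\FI})=\Lie_\infty$, because it is an open $\bF[t]$-submodule. Thus Fang's two modules are $\pol(U)$ and $\Cl_F(n)$, in agreement with \cite{G3}. The covolume of $\pol(U)$ with respect to $\Lie$ is therefore $\zeta_F(n)/|\Cl_F(n)|$.

We transport this to $\FI^n$ by $\psi(x)=(x|_{t=\theta},T'(bx))$, and measure covolumes with respect to $\cO\oplus\cJ_n$. By \eqref{eq:key}, $\psi(\pol U)$ is an extension of $\delta_n(U)$ by $\lambda(Z)$. Its covolume is thus $R_n(F)\cdot|\operatorname{coker}\delta_n|$.

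It remains to compute the covolume of $\psi(\Lie)$. Let $I$ be the diagonal ideal of $\cO\otimes\cO$. The map $\alpha\otimes\beta\mapsto\alpha T(\beta)$ sends $(\cO\otimes\cO)/I^n$ onto $\cO\oplus\cJ_n$. It identifies $I^j/I^{j+1}=(\Omega^1_{\cO/\bF})^{\otimes j}$ with $\mathfrak D^{-j}X^j$, where $\mathfrak D$ is the different of $F/K$. The corresponding graded piece of $T(\Lie)$ is $\cO X^j$. So $T(\Lie)$ has covolume $\mathfrak d_F^{\,n(n-1)/2}$.

Multiplication by $b$ on $\Lie_F$ has determinant $b(\theta)^{nd}$. One obtains $\psi(x)$ from $T(bx)$ by dividing the first coordinate by $b(\theta)=L_{k-1}^n$. Hence $\psi(\Lie)$ has covolume $\mathfrak d_F^{\,n(n-1)/2}L_{k-1}^{\,n(n-1)d}$, and the formula follows.
\end{proof}

\section{Motives whose Hodge filtration is not horizontal}
In this section we prove Theorem \ref{thm:sharp}. For its first part, we compare two determinants of different sizes, and show that the algebraic relations among their entries are homogeneous.

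\subsection{Results from difference Galois theory}
Let $X$ be the dual of an effective, rigid analytically trivial $t$-motive over $\oK$. Let $\Upsilon$ be the matrix of a basis of $\tau$-invariants of $X\otimes\CI\langle t\rangle$, and let $X_B$ be their $\bF(t)$-span. The \emph{periods} of $X$ are the entries of $\Upsilon^{(1)}(\theta)$. We use the following results of Papanikolas \cite[Thms.~3.3.15, 4.3.1, 4.5.10, and 5.2.2 with its proof]{Pap}.
\begin{itemize}
\item The rigid analytically trivial difference modules over $\oK(t)$ form a neutral Tannakian category over $\bF(t)$. The group of an object is smooth. Its dimension is the transcendence degree over $\oK(t)$ of the entries of a fundamental matrix.
\item For $X$ as above, with group $\Gamma_X\subset\mathrm{GL}(X_B)$, the periods have transcendence degree $\dim\Gamma_X$ over $\oK$.
\end{itemize}
In his notation, $\Phi$ is the inverse transpose of the matrix of $\tau$, which has polynomial entries, and $\Psi$ is the inverse transpose of $\Upsilon^{(1)}$.

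Suppose that $X$ is defined over the separable closure $K^s$. Then the endomorphisms of $X\otimes\oK(t)$ lie in $\operatorname{End}(X_{K^s})\otimes\bF(t)$. Indeed, in a basis they satisfy $f=\Theta f^{(1)}\Theta^{-1}$, which forces their coefficients to be separable. In an infinite Frobenius orbit, the first pole of $f$ could only be $\theta$ and the last only $\theta^{1/q}$. So all poles of $f$ lie in $\overline\bF$, and can be cleared by an element of $\bF[t]$.

The second part of the next lemma is in the spirit of Hardouin's theorem \cite{Har}.

\begin{Lemma}\label{lem:galois}
Assume moreover that $X$ is semisimple and pure of negative weight.
\begin{enumerate}
\item The ideal of algebraic relations over $\oK$ among the periods of $X$ is homogeneous.
\item Let $\xi\in X\otimes\CI\langle t\rangle$ with $(1-\tau)\xi\in X'_{K^s}$. There is a decomposition $X=X_1\oplus X_2$ up to isogeny such that the components of $\xi$ have the following properties. The vector $\tau\xi_1\bmod\fj$ is a generic point of $\HdR(X_1)$ over the field of periods of $X$, and $\xi_2\in X_{2,B}+X_{2,K^s}\otimes\bF(t)$.
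\end{enumerate}
\end{Lemma}
\begin{proof}
Pure objects of distinct weights have no common nonzero subquotient. So the category generated by $X$ is graded by the weight, and $\Gamma_X$ contains the scalars.

(1) Scalars act trivially on $X\otimes X^\vee$, whose group thus has dimension $<\dim\Gamma_X$. Evaluation at $\theta$ does not increase transcendence degrees. Hence the products of an entry of $\Upsilon^{(1)}(\theta)$ with an entry of its inverse generate a field of transcendence degree $<\dim\Gamma_X$. This field contains all ratios of periods. A nonzero period is therefore transcendental over the field of ratios, which is the claim.

(2) Let $\Gamma$ be the group of the extension of $\one$ by $X$ defined by $(1-\tau)\xi$. This extension is again dual to an effective motive. The group $\Gamma$ acts faithfully on the affine space $\xi+X_B$, with linear part $\Gamma_X$.

Over $\overline{\bF(t)}$, an element of $\Gamma$ with linear part $t$ has a unique fixed point, which we take as origin. The Zariski closure of its powers is the group of all homotheties, so these lie in $\Gamma$. If $x\mapsto gx+y$ lies in $\Gamma$, then so does $x\mapsto gx+uy$ for all $u\neq0$ by conjugation, and for $u=0$ because $\Gamma$ is closed. Thus $\Gamma=V\rtimes\Gamma_X$ for a $\Gamma_X$-stable linear space $V$ of translations.

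As $\Gamma$ is smooth, $V$ is the space of translations in its Lie algebra, and is defined over $\bF(t)$. So $V=X_{1,B}$ for a subobject $X_1$; let $X_2$ be a complement. The group $\Gamma$ has a unique fixed point in $(\xi+X_B)/V$. This point is rational over $\bF(t)$, since invariants commute with extension of scalars. By Tannakian duality, $\xi_2-\beta$ is then rational in $t$ for some $\beta\in X_{2,B}$. Lemma \ref{lem:xi} and \eqref{eq:descent} give the assertion on $\xi_2$.

The periods of the extension are therefore generated over those of $X$ by the $\dim V$ coordinates of $\tau\xi_1\bmod\fj$. Since $\dim\Gamma=\dim V+\dim\Gamma_X$, these coordinates are algebraically independent over the periods of $X$.
\end{proof}

\subsection{The criterion for Taelman's conjecture}
Let $\uM$ be as in Theorem \ref{thm:sharp}(1). By Theorem \ref{thm:general}, horizontality implies (T). We prove the converse.

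We first express polar parts through periods. Let $X$ be a direct sum of copies of $\uM$. Let $K^s$ act on $\Lie(X)_{K^s}$ through the fields $\tilde F$, and let $h:\HdR\cong H\to\Lie(X)_{K^s}$ be the natural map, which is then $K^s$-linear. For $\xi$ as in Lemma \ref{lem:galois} and $e=(1-\tau)\xi$, put
\[
\nu(\xi)=\sum_{k<N}\ell_k(e)+h(\tau^N\xi\bmod\fj)\ \in\ \Lie(X)_{K^s}\otimes_{K^s}\CI\qquad(N\gg0).
\]
This does not depend on $N$, because $\ell_N(e)=h(\tau^Ne\bmod\fj)$ for large $N$. The map $\nu$ commutes with endomorphisms of $X$ and vanishes on $X_{K^s}$. By Lemma \ref{lem:xi}, it agrees with $\pol$ on units.

Assume (T), and put $w=\dim W$ and $w'=\dim W^\nabla$. By Theorem \ref{thm:general}, there are $z_1,\dots,z_{w'}\in Z(\uM)$, $x_1,\dots,x_w\in U(\uM)$ and $\kappa\in K^\times$ with
\begin{equation}\label{eq:twodets}
\det{}_{W^\nabla}\big(\nu(z_i)\big)=\kappa\cdot\det{}_W\big(\nu(x_i)\bmod\fj\big)\neq0 .
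\end{equation}
Apply Lemma \ref{lem:galois} to $X=\uM^{w'}\oplus\uM^w$ and $\xi=((z_i),(x_i))$.

The functor $Q=\Lie/W^\nabla$ is additive, hence exact on semisimple objects. We have $\delta(\xi_2)=0$ and $\delta(z_i)=0$. So $\delta(\xi)$ lies in
\[
Q(X_1)\cap Q(0\oplus\uM^w)=Q(X_3),\qquad X_3=X_1\cap(0\oplus\uM^w).
\]
Since $\Lie=W^\nabla+\fj\Lie$, we can represent $\delta(\xi)$ by some $y_0\in\fj\Lie(X_3)_{K^s}$.

By Lemma \ref{lem:galois}(2), $\nu(\xi_1)-y_0$ is a generic point of $W^\nabla(X_1)$ over the field of periods, and the coordinates of $\nu(\xi_2)$ are linear forms in the periods. By Lemma \ref{lem:galois}(1), the Zariski closure of $\nu(\xi)-y_0$ over $\oK$ is a cone. Hence, for all $u\in\oK$, the point $y_0+u(\nu(\xi)-y_0)$ satisfies the equation in \eqref{eq:twodets}.

The first $w'$ components of $y_0$ are zero, and the others vanish modulo $\fj$. So the two sides of \eqref{eq:twodets} are multiplied by $u^{w'}$ and $u^w$ respectively. Thus $w=w'$, and $\Fil^0$ is horizontal.\qed

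\subsection{Two counterexamples}
Let $N$ be a nilpotent and $B$ an invertible $r\times r$ matrix over the constant field of $F$. Let $\uM(N,B)$ be $\cO[t]^r$ with
\[
\tau x=(t-\theta-N)^{-1}Bx^{(1)}.
\]
It is dual to the motive of the $t$-module $t\mapsto\theta+N+B\tau$, has good reduction everywhere, and is pure of weight $-1$. Multiplication by $t-\theta-N$ identifies $\Lie_F$ with $F^r$, on which $t$ acts by $\theta+N$. In particular $W=F^r/NF^r$.

This motive is rigid analytically trivial. Indeed, by Lang's theorem we may assume $B=1$ after a change of basis over $\overline\bF$. Then $G=(t-\theta)\Theta$ satisfies $\|G-1\|<1$, and $\omega\cdot GG^{(1)}G^{(2)}\cdots$ is a fundamental matrix.

\begin{proof}[End of the proof of Theorem \ref{thm:sharp}]
(1) The $t$-module of the statement corresponds to $N=\left(\begin{smallmatrix}0&1\\0&0\end{smallmatrix}\right)$ and $B=\left(\begin{smallmatrix}0&1\\1&0\end{smallmatrix}\right)$. By Proposition \ref{prop:H} with $k=1$, $W^\nabla$ is the $\bF(t)$-span of the columns of $B$. As $a(t)e_1+b(t)e_2=(a(\theta)+b'(\theta),b(\theta))$, it has dimension $2$. But $\dim W=1$, so $\Fil^0$ is not horizontal.

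It remains to check simplicity. By purity, a submotive of rank one over $\oK$ is isomorphic to $\uA(1)$. It yields a nonzero $y\in\oK[t]^2$ with
\[
y=\Big(1+\frac N{t-\theta}\Big)By^{(1)}.
\]
For every absolute value of $\oK$, the matrix on the right is an isometry for the Gauss norm, so $\|y\|=\|y\|^q=1$. Hence $y\in\overline\bF[t]^2$. As $\theta$ is transcendental over $\overline\bF(t)$, we get $y=By^{(1)}$ and $Ny=0$. This forces $y=0$, a contradiction.

(2) Let $\gamma\in\bF_{q^2}\setminus\bF$. Take $r=3$, $Ne_1=Ne_2=0$, $Ne_3=e_1+\gamma e_2$, and $\uM=\uM(N,1)$. This is an iterated extension of copies of $\uA(1)$. As $q>2$, we have $\tilde\pi\notin\FI$, so $\Lambda^+=0$ for both $\uA(1)$ and $\uM$.

Suppose that functorial submodules satisfying (G) are given. The lattice attached to $\uA(1)$ contains $K$-linearly independent elements $u_1,u_2\in\FI$. By Section \ref{sec:carlitz}, they are Carlitz logarithms of elements of $\cO$. Carlitz logarithms of algebraic elements which are linearly independent over $K$ are algebraically independent \cite{Pap}. So $u_1,u_2,\gamma u_1,\gamma u_2$ are linearly independent over $K$.

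The vectors $e_1$ and $e_2$ define morphisms $\uA(1)\to\uM$, and $e_1=-\gamma e_2$ in $W$. By functoriality, the lattice attached to $\uM$ contains the four vectors $u_ie_2$ and $\gamma u_ie_2$. They generate an $A$-module of rank $4$ inside the two-dimensional $\KI$-space $\FI e_2$. This contradicts discreteness.
\end{proof}

\begin{thebibliography}{ANT22}
\bibitem[ABP04]{ABP} G.~W. Anderson, W.~D. Brownawell, M.~A. Papanikolas, \emph{Determination of the algebraic relations among special $\Gamma$-values in positive characteristic}, Ann. of Math. 160 (2004).
\bibitem[AT90]{AT} G.~W. Anderson, D.~S. Thakur, \emph{Tensor powers of the Carlitz module and zeta values}, Ann. of Math. 132 (1990).
\bibitem[ANT20]{ANT1} B. Angl\`es, T. Ngo Dac, F. Tavares Ribeiro, \emph{On special $L$-values of $t$-modules}, Adv. Math. 372 (2020).
\bibitem[ANT22]{ANT2} B. Angl\`es, T. Ngo Dac, F. Tavares Ribeiro, \emph{A class formula for admissible Anderson modules}, Invent. Math. 229 (2022).
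\bibitem[APT18]{APT} B. Angl\`es, F. Pellarin, F. Tavares Ribeiro, \emph{Anderson--Stark units for $\bF_q[\theta]$}, Trans. Amer. Math. Soc. 370 (2018).
\bibitem[CGL26]{CGL} X. Caruso, Q. Gazda, A. Lucas, \emph{Class formulas for effective Anderson motives}, arXiv:2609.17321.
\bibitem[Fan15]{Fang} J. Fang, \emph{Special $L$-values of abelian $t$-modules}, J. Number Theory 147 (2015).
\bibitem[Gaz1]{G1} Q. Gazda, \emph{On the integral part of $A$-motivic cohomology}, arXiv:2201.09304.
\bibitem[Gaz2]{G2} Q. Gazda, \emph{Regulators in the arithmetic of function fields}, arXiv:2207.03461, version current in December 2026.
\bibitem[Gaz3]{G3} Q. Gazda, \emph{A Barsotti--Weil isomorphism for Taelman units}, arXiv:2611.32767.
\bibitem[GM22]{GM} Q. Gazda, A. Maurischat, \emph{Carlitz twists: their motivic cohomology, regulators, zeta values and polylogarithms}, arXiv:2212.02972.
\bibitem[GG26]{GG} O. Gezmi\c{s}, N. Green, \emph{Mellin transform formulas for special values of Goss $L$-functions}, arXiv:2611.09821.
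\bibitem[Har11]{Har} C. Hardouin, \emph{Unipotent radicals of Tannakian Galois groups in positive characteristic}, S\'emin. Congr. 23, Soc. Math. France (2011).
\bibitem[Pap08]{Pap} M.~A. Papanikolas, \emph{Tannakian duality for Anderson--Drinfeld motives and algebraic independence of Carlitz logarithms}, Invent. Math. 171 (2008).
\bibitem[Pin97]{Pink} R. Pink, \emph{Hodge structures over function fields}, preprint (1997).
\bibitem[Tae09]{T1} L. Taelman, \emph{Special $L$-values of $t$-motives: a conjecture}, Int. Math. Res. Not. (2009).
\bibitem[Tae12]{T2} L. Taelman, \emph{Special $L$-values of Drinfeld modules}, Ann. of Math. 175 (2012).
\bibitem[Yu91]{Yu} J. Yu, \emph{Transcendence and special zeta values in characteristic $p$}, Ann. of Math. 134 (1991).
\bibitem[Zag91]{Zagier} D. Zagier, \emph{Polylogarithms, Dedekind zeta functions and the algebraic $K$-theory of fields}, Progr. Math. 89 (1991).
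\end{thebibliography}

\end{document}
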